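\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\rist}{\mathrm{rist}}
\newcommand{\Cs}{$C^*$-al\-ge\-bra}

\title{Just-infinite $C^*$-algebras and finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

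\begin{document}
\maketitle

\begin{abstract}
Grigorchuk, Musat and R\o rdam proved that the primitive ideal space of a separable just-infinite \Cs{} belongs to a list of spaces $Y_n$, $0\le n\le\infty$. We remove the separability assumption, and we show that the characteristic sequences in the case $n=\infty$ are exactly the sequences tending to infinity. We then realize every $Y_n$ with $n\ge1$ by the just-infinite full group \Cs{} of a finitely generated group. In particular, there is an infinite finitely generated simple group all of whose non-trivial unitary representations are weakly equivalent, and there is a finitely generated amenable hereditarily just-infinite group which is not virtually cyclic.

We also prove the conjecture that the Koopman representation of the Grigorchuk group generates a just-infinite \Cs, and we characterize the weakly branch groups with this property.
\end{abstract}

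\section{Introduction}

A \Cs{} is \emph{just-infinite} if it has infinite dimension, while each of its non-zero closed two-sided ideals has finite codimension. These algebras were introduced by Grigorchuk, Musat and R\o rdam in \cite{GMR}. By their classification, \cite[Theorem 3.10]{GMR}, a separable just-infinite \Cs{} has primitive ideal space $Y_n$ for some $0\le n\le\infty$; this space consists of one dense point and $n$ closed points. The algebra is simple if $n=0$, it is an extension of a simple algebra by a finite dimensional one if $1\le n<\infty$, and it is residually finite dimensional (RFD) if $n=\infty$. The aim of this paper is to complete this classification, and to show that it is realized by finitely generated groups.

In Section~\ref{sec:class} we prove that the classification holds without separability. When $n=\infty$, the dimensions of the finite dimensional irreducible representations form the \emph{characteristic sequence} of the algebra, and \cite[Question 4.2]{GMR} asks which sequences occur. R\o rdam, \cite{Ro}, realized all infinite dimensional metrizable Choquet simplices as trace simplices of RFD just-infinite algebras and obtained uncountably many characteristic sequences, but left this question open. Theorem~\ref{thm:sequences} says that every sequence tending to infinity occurs.

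Section~\ref{sec:groups}, the main part of the paper, concerns groups $G$ for which the full group \Cs{} $C^*(G)$ is just-infinite. Hall's universal group is an example with $n=1$, see \cite{BHPS} and \cite[Section 6]{GMR}. Examples with $n=\infty$ were constructed by Belyaev, Grigorchuk and Shumyatsky, \cite{BGS}, see also \cite{GS}. All these groups are locally finite, and we know of no earlier finitely generated example. We show in Theorem~\ref{thm:groups} that there is one for every $1\le n\le\infty$. This is the whole possible range, since the trivial representation excludes $n=0$. For $n=\infty$ our group is amenable and hereditarily just-infinite. To our knowledge, $\Z$ and the infinite dihedral group were the only finitely generated groups known to have these two properties.

Our groups are limits of finite extensions of commutator subgroups of topological full groups, and the construction rests on the theorems of Matui, \cite{Ma}, and Juschenko--Monod, \cite{JM}. We also use approximation of these groups by finite groups, as in \cite{GM}, and the known device of preserving almost invariant sets along a sequence of finitely presented groups, cf.\ \cite{OOS}. (Finitely presented covers of topological full groups are also studied in \cite{BO}.) The new ingredient is a surgery on Schreier graphs. It maps a finitely presented cover of one group in our class onto another group in the class, in which finitely many prescribed elements move a common point.

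In Section~\ref{sec:koopman} we turn to the Koopman representation $\pi$ of a group acting on a rooted tree. For the Grigorchuk group $\cG$, the algebra $\pi(\C[\cG])$ is just-infinite, \cite[Theorem 7.2]{GMR}, see also \cite{Ba}, and \cite[Conjecture 7.1]{GMR} predicts that so is its completion $C^*_\pi(\cG)$. We prove the conjecture and find all ideals of this \Cs. More generally, Theorem~\ref{thm:koopman} gives a necessary and sufficient condition for $C^*_\pi(G)$ to be just-infinite, for any countable weakly branch group $G$. The condition holds for all amenable branch groups. The closest earlier $C^*$-algebraic result that we know is Scarparo's description, \cite{Sc}, of the Koopman \Cs{} of a topological full group.

\section{Preliminaries}

We collect here the facts about ideals, topological full groups and permutation groups that will be needed. All ideals are two-sided.

\subsection{Ideals}

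For $0\le n\le\infty$, the space $Y_n$ consists of a point $0$ and $n$ further points (countably many, if $n=\infty$). Its proper closed subsets are the finite sets not containing $0$.

The following lemma is a form of the compression argument familiar from simplicity proofs for crossed products, cf.\ \cite{AS}.

\begin{lemma}\label{lm:excise}
Let $J$ be a closed ideal in a \Cs{} $A$, and let $b,z\in A$ satisfy $\mathrm{dist}(b,J)<1$ and $z^*bz=z^*z$. Then $z\in J$.
\end{lemma}

\begin{proof}
In $A/J$ we have $\|z+J\|^2\le\|b+J\|\,\|z+J\|^2$ and $\|b+J\|<1$.
\end{proof}

\subsection{Topological full groups and finitary permutations}

Let $\cA$ be a finite alphabet, and let $T$ be the shift on $\cA^\Z$, so that $(Tx)_i=x_{i+1}$. If $\cA$ carries an action of a finite group $E$, then an \emph{$E$-subshift} is a closed subset of $\cA^\Z$ invariant under $E$ and $T^{\pm1}$. Minimality always refers to $T$ alone. A subshift is \emph{separated} if its points satisfy $x_i\ne x_j$ for $0<|i-j|\le4$. An $E$-subshift without periodic points becomes separated after recoding by long blocks.

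For a word $w$ of odd length, let $[w]$ be the corresponding cylinder set, centered at $0$. If $U$ is a clopen set such that $T^{-1}U$, $U$, $TU$ are disjoint, let $\gamma_U$ be the homeomorphism which equals $T$ on $T^{-1}U\cup U$, equals $T^{-2}$ on $TU$, and is the identity elsewhere.

Let $X$ be an infinite minimal subshift. Its topological full group $[[T]]$ consists of the homeomorphisms $x\mapsto T^{n(x)}x$ with $n$ continuous. We write $Q(X)$ for the commutator subgroup of $[[T]]$. The \emph{index} of $g\in[[T]]$ is the number of points that $g$ moves from $\{T^ix:i\le0\}$ to $\{T^ix:i>0\}$, minus the number that it moves the other way. It is independent of $x$ and defines a homomorphism to $\Z$, see \cite[Section 5]{GPS}. Its kernel is denoted by $[[T]]_0$.

\begin{theorem}[Matui, Juschenko--Monod]\label{thm:full}
Let $X$ be an infinite minimal subshift.
\begin{enumerate}
\item $Q(X)$ is infinite and simple, and $[[T]]_0/Q(X)$ is an elementary abelian $2$-group.
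\item If $X$ is separated, then $Q(X)$ is generated by the elements $\gamma_{[w]}$, where $w$ has length $3$.
\item $[[T]]$ is amenable.
\end{enumerate}
\end{theorem}

\noindent See \cite[Theorems 4.8 and 4.9]{Ma} for (i), the proof of \cite[Theorem 5.4]{Ma} for (ii), and \cite{JM} for (iii).

For an infinite set $\Delta$, let $\Alt(\Delta)$ be the simple group of even finitary permutations of $\Delta$. By the Jordan--Wielandt theorem, a primitive permutation group on $\Delta$ which contains a non-trivial finitary permutation contains $\Alt(\Delta)$. Moreover, every isomorphism $\Alt(\Delta)\to\Alt(\Delta')$ is induced by a unique bijection $\Delta\to\Delta'$. See \cite[Theorems 3.3D and 8.2A]{DM}.

\section{The classification, and the characteristic sequences}\label{sec:class}

Separability enters \cite[Theorem 3.10]{GMR} in two ways: it makes the primitive ideal space countable, and it makes prime \Cs s primitive. For just-infinite algebras, both conclusions hold automatically.

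\begin{theorem}\label{thm:class}
An infinite dimensional \Cs{} $A$, separable or not, is just-infinite if and only if $\Prim(A)\cong Y_n$ for some $0\le n\le\infty$ and all non-faithful irreducible representations of $A$ are finite dimensional. In that case $A$ is primitive, and:
\begin{itemize}
\item[$(\alpha)$] if $n=0$, then $A$ is simple;
\item[$(\beta)$] if $1\le n<\infty$, then $A$ has a simple essential ideal $I_0$ such that $A/I_0$ is a direct sum of $n$ matrix algebras;
\item[$(\gamma)$] $n=\infty$ if and only if $A$ is RFD, and then the characteristic sequence tends to infinity.
\end{itemize}
\end{theorem}

\begin{proof}
Let $A$ be just-infinite. Each non-zero primitive ideal $I$ satisfies $A/I\cong M_{k(I)}$ for some $k(I)$, and is therefore a closed point. A non-zero element of $A$ lies in only finitely many primitive ideals, because the closed ideal it generates has finite codimension. For each $k$, the infinite dimensional algebra $A$ contains $k$ pairwise orthogonal non-zero positive elements. Hence $k(I)\ge k$ for all but finitely many $I$. In particular, $\Prim(A)$ is countable.

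The space $\Prim(A)$ is a Baire space, \cite[Theorem 4.3.5]{Pe}. If $0$ were not primitive, some closed point $I\ne0$ would therefore be open. The corresponding ideal $I'\ne0$ satisfies $I\cap I'=0$, so $A$ would embed in the finite dimensional algebra $A/I\oplus A/I'$. Thus $0$ is primitive. The proper closed subsets of $\Prim(A)$ are the hulls of the non-zero closed ideals, that is, the finite sets not containing $0$. Hence $\Prim(A)\cong Y_n$.

Conversely, under the stated conditions each non-zero closed ideal is an intersection of finitely many primitive ideals of finite codimension, so $A$ is just-infinite.

Let $I_0$ be the intersection of all non-zero primitive ideals. If $n=\infty$, then $I_0=0$ and $A$ is RFD. If $n<\infty$, then $I_0$ is the smallest non-zero closed ideal, so it is simple and essential, and all finite dimensional representations vanish on it.
\end{proof}

\noindent There is no further restriction on the characteristic sequence.

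\begin{theorem}\label{thm:sequences}
Every sequence $\{k_j\}_{j=1}^\infty$ of positive integers tending to infinity is the characteristic sequence of a unital RFD just-infinite AF-algebra.
\end{theorem}

\begin{proof}
We choose integers $p_n\ge1$ and $m_1<m_2<\cdots$, and put
$$A_n=B_n\oplus\bigoplus_{j\le m_n}M_{k_j},\qquad B_n=M_{p_n}\oplus M_{p_n+1}.$$
As $p_n$ and $p_n+1$ are coprime, both $B_n$ and $A_n$ embed unitally in $M_k$ for all large $k$. Start with $p_1=1$. Given $p_n$, take $m_n$ so large that $B_n$ embeds unitally in $M_{k_j}$ for all $j>m_n$. Then take $p_{n+1}$ so large that $A_n$ embeds unitally in both summands of $B_{n+1}$. Define $A_n\to A_{n+1}$ by these two embeddings, the identity maps of $M_{k_j}$ for $j\le m_n$, and unital embeddings $B_n\to M_{k_j}$ for $m_n<j\le m_{n+1}$. The inductive limit $A$ has pairwise inequivalent irreducible representations $\pi_j\colon A\to M_{k_j}$, given by the coordinate projections.

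A non-zero closed ideal $J$ meets some $A_{n-1}$ non-trivially, and hence contains $B_n$. By induction, for each $l\ge n$ it contains the summands $B_l$ and $M_{k_j}$, $m_n<j\le m_l$, of $A_l$. So $A/J$ is a quotient of $\bigoplus_{j\le m_n}\pi_j(A)$. Thus $A$ is just-infinite, and its non-zero primitive ideals are the kernels of the $\pi_j$.
\end{proof}

\section{Just-infinite group \Cs s of finitely generated groups}\label{sec:groups}

This section is devoted to the following theorem, whose proof is completed in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:groups}
For each $1\le n\le\infty$ there is a finitely generated amenable group $G$ such that $\C[G]$ and $C^*(G)$ are just-infinite and $\Prim(C^*(G))\cong Y_n$. Moreover:
\begin{enumerate}
\item For $n=1$, the group $G$ is simple, and the augmentation ideal is the only non-zero proper closed ideal of $C^*(G)$.
\item For $n=\infty$, the group $G$ is hereditarily just-infinite, that is, it is residually finite and all its normal subgroups of finite index are just-infinite.
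\end{enumerate}
\end{theorem}

\noindent In case (i), every unitary representation in which $G$ acts non-trivially is faithful on $C^*(G)$, so all such representations are weakly equivalent. None of the groups is virtually abelian, since $C^*(G)$ has an infinite dimensional irreducible representation.

\subsection{A criterion}

Our criterion uses commuting conjugates of finite subgroups, in the spirit of the locally finite examples in \cite{BHPS,BGS}.

\begin{proposition}\label{prop:criterion}
Let $G$ be an amenable group. Suppose that for each finite set $W\subseteq G\setminus\{1\}$ there is a subgroup $L\cong A_5$ which commutes with $g^{-1}Lg$ for all $g\in W$. Then $G$ is infinite. Moreover, every non-zero ideal of $\C[G]$, and every non-zero closed ideal of $C^*(G)$, contains $1-t$ for some $t\in G\setminus\{1\}$.
\end{proposition}

\begin{proof}
If $G$ were finite, the choice $W=G\setminus\{1\}$ would force $L$ to be abelian.

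Let $J$ be a non-zero closed ideal of $C^*(G)=C^*_\lambda(G)$. The canonical trace is faithful, so $J$ contains an element of trace $1$. Hence $\mathrm{dist}(b,J)<1$ for some $b=1+\sum_{g\in W}b_gg$, where $W\subseteq G\setminus\{1\}$ is finite. Applying the hypothesis to the elements $gh^{-1}$, for distinct $g,h\in W\cup\{1\}$, we find $L\cong A_5$ such that the groups $g^{-1}Lg$, $g\in W\cup\{1\}$, commute pairwise. Take $t\in L$ of order $3$, and consider the projections
$$e=\tfrac13(1+t+t^2),\qquad p=(1-e)\prod_{g\in W}g^{-1}eg.$$
For $g\in W$ we have $pgp=p(1-e)g(g^{-1}eg)p=0$. Thus $pbp=p$, and $p\in J$ by Lemma~\ref{lm:excise}.

In the five irreducible representations of $A_5$, the projection $e$ has ranks $1,1,1,2,1$. So $g^{-1}eg$ generates $\C[g^{-1}Lg]$ as an ideal. Since these algebras commute, we can remove the factors $g^{-1}eg$ from $p$ one at a time without leaving $J$. Hence $1-e\in J$, and $1-t=(1-t)(1-e)\in J$.

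For an ideal of $\C[G]$, take $b$ in the ideal and argue in the same way.
\end{proof}

\subsection{Models and defects}

Let $P$ be a finitely presented group, let $q\colon P\to E$ be a surjection onto a finite group, and let $X$ be an $E$-subshift. A \emph{cocycle} on $X$ is a continuous map $c\colon P\times X\to\Z$ such that
$$c(1,x)=0,\qquad c(gh,x)=c(g,hx)+c(h,x),\qquad\text{where } hx=q(h)T^{c(h,x)}x.$$
The last formula defines an action of $P$ on $X$.

\begin{lemma}\label{lm:transfer}
Let $c$ be a cocycle on $X$, and let $W\subseteq P$ be finite. If $D$ is large enough, then every $E$-subshift whose words of length $D$ occur in $X$ carries a cocycle which, for $g\in W$, is the same function of finitely many coordinates as $c(g,\cdot)$.
\end{lemma}

\begin{proof}
Choose a finite symmetric generating set containing $W$, and a finite set of defining relators which includes the words $ss^{-1}$. For each generator $s$, define $c(s,\cdot)$ on the new subshift by the same formula as on $X$, and extend to words by the cocycle identity. The value on a relator depends only on a bounded window of coordinates, and it vanishes if that window occurs in $X$.
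\end{proof}

\begin{definition}
A \emph{model} of $P$ over $E$ is an infinite minimal $E$-subshift $X$, on which $E$ acts faithfully, together with a cocycle, such that the image $\Gamma$ of $P$ in $\mathrm{Homeo}(X)$ contains $Q(X)$ as a subgroup of finite index.
\end{definition}

\noindent In a model, $E\times\Z$ acts freely on $X$. Indeed, $eT^nx=x$ implies $T^{n|E|}x=x$, so $n=0$; and the fixed set of $e$ is closed and $T$-invariant. It follows that $q$ and $c$ factor through $\Gamma$. The group $\Gamma$ is amenable, and it normalizes $Q(X)$. As $Q(X)$ is infinite and simple, it is contained in the image of every finite index subgroup of $P$.

Fix a model of $P$. Let $Y$ be a finite $P$-set \emph{over $E$}, meaning that it has an equivariant map $y\mapsto\bar y$ to $E$. For $x\in X$, the \emph{strip} $(Y,x)$ is the set $Y\times\Z$ with the action
\begin{equation}\label{eq:strip}
g(y,n)=\big(gy,\;n+c(g,\bar yT^nx)\big).
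\end{equation}
This applies in particular when $Y$ is a finite quotient $F$ of $P$ through which $q$ factors, with $P$ acting by left translation.

\begin{definition}
A \emph{defect} over such a group $F$ is a transitive action of $P$ on $\Omega=F\times\Z$ such that the projection onto $F$ is equivariant and, for some $x^+,x^-\in X$, each $g\in P$ acts on $(f,n)$ as in the strip $(F,x^\pm)$ whenever $\pm n$ is large enough (depending on $g$). The defect is \emph{rigid} if:
\begin{itemize}
\item[(R1)] the action does not factor through $\Gamma$;
\item[(R2)] whenever $a\in F$, $\bar a=1$, and an equivariant map $\Omega\to\Omega$ takes some point $(f,n)$ to $(fa,n)$, we have $a=1$.
\end{itemize}
\end{definition}

\subsection{From rigid defects to new models}

Fix a model $X$, which we may take to be separated, and a rigid defect $\Omega$ over $F$. Let $K$ be the kernel of $P\to F$, and let $N$ be the kernel of the action of $K$ on $X$. The orbits of $K$ in $\Omega$ are the \emph{rows} $\{f\}\times\Z$, and $N$ acts on $\Omega$ by finitary permutations.

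\begin{lemma}\label{lm:alt}
The image of $N$ in $\mathrm{Sym}(\Omega)$ contains $\prod_{f\in F}\Alt(\{f\}\times\Z)$.
\end{lemma}

\begin{proof}
Choose a finite symmetric set $\Sigma\subseteq K$ with two properties. First, for each letter $b$ it contains a lift $k_b$ of $\gamma_{[b]}$. Second, whenever $y,y'\in X$ and $y_0\ne y_0'$, some $k\in\Sigma$ satisfies $c(k,y)=0$ and $c(k,y')=\pm1$. This is possible by compactness: one of the two sets $\{y',T^{\pm1}y',T^{\pm2}y'\}$ misses $y$, so a suitable $\gamma_U^{\pm1}$ works in a neighborhood of $(y,y')$.

Take $r$ such that the elements of $\Sigma$ act as in the strips at all $(f,n)$ with $\pm n\ge r\ge1$. The \emph{label} of such a point is $\bar fT^nx^\pm\in X$, and its \emph{letter} is the zeroth coordinate of the label. Call $(f,n)$ \emph{right} if $n>r$, \emph{left} if $n<-r$, and \emph{outer} in either case. For $u=(f,n)$, write $u+i=(f,n+i)$.

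\medskip\noindent
\emph{Step 1. Each $P$-orbit $O$ of pairs of distinct points contains a pair of outer points with different letters.} Suppose not. If $(u,v)\in O$ and both points are outer, they have a common letter $b$. Applying $k_b^{\pm1}$ shows that $(u\pm1,v\pm1)\in O$. We refer to this as sliding.

The element $a=f^{-1}f'$ is the same for all pairs $((f,n),(f',n'))\in O$. If both points of such a pair are right, or both are left, then sliding outwards shows that their labels agree on a half-line. Hence $\bar f'\bar f^{-1}T^{n'-n}$ fixes any limit point of the corresponding half-orbit of the first label. By freeness,
\begin{equation}\label{eq:side}
n'=n\quad\text{and}\quad\bar a=1.
\end{equation}

Next, for each $v$ there are only finitely many $u$ with $(u,v)\in O$. Otherwise infinitely many of them are on one side, say right. Take $g\in P$ such that $gv$ is right. Infinitely many of the points $gu$ are still right, which contradicts \eqref{eq:side}.

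There is therefore $n_0>r$ such that $v$ is outer whenever $((1,n),v)\in O$ and $n\ge n_0$. Let $u=(1,n_0)$, and let $(u,v)\in O$; such $v$ exists by transitivity. If $v$ were left, sliding to the right would contradict the choice of $n_0$. So $v$ is right, and \eqref{eq:side} gives $v=(a,n_0)$ and $\bar a=1$. As $v$ is unique, $O$ is the graph of an equivariant map. Now (R2) gives $a=1$, so $u=v$, a contradiction.

\medskip\noindent
\emph{Step 2. Distinct points have distinct stabilizers in $K$, and $K$ is primitive on each row.} Since $K$ is normal in $P$, Step 1 allows us to consider only pairs $u,v$ of outer points with different letters. Some $k\in\Sigma$ then fixes $u$ and takes $v$ to $v\pm1$. This proves the first claim.

A block for $K$ containing $u$ and $v$ thus contains two consecutive points $w,w+1$, one of which is outer. Suppose they are on the right side; the other case is symmetric. If $b$ is the letter of $w+1$, then $k_b$ takes $(w,w+1)$ to $(w+1,w+2)$, so the block contains $w+2$. By induction it contains a half-row. Each element of $K$ has bounded displacement, so the block meets all its $K$-translates. It is therefore the whole row.

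\medskip\noindent
\emph{Step 3.} Let $N_0=\Ker(P\to\Gamma)$, so that $[N_0,K]\subseteq N$. If $N$ acted trivially on $\Omega$, then $u$ and $gu$ would have the same stabilizer in $K$ for all $g\in N_0$ and $u\in\Omega$. By Step 2, this contradicts (R1). Being normal in $P$, the group $N$ hence acts non-trivially on every row.

By the Jordan--Wielandt theorem, the image of $K$ on each row contains the alternating group, and so does the image of its normal subgroup $N$. Thus $[N,N]$ maps onto the alternating group of each row. Suppose that the kernels for two different rows coincide. Then there is a unique $[N,N]$-equivariant bijection between these rows. By uniqueness it is $K$-equivariant, contrary to Step 2. The kernels are therefore pairwise distinct. Since the quotients are non-abelian and simple, $[N,N]$ maps onto their product.
\end{proof}

\noindent We shall repeat the defect along the orbits of a new minimal subshift, provided by the next lemma.

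\begin{lemma}\label{lm:minimal}
Let a finite group $F$ act on a finite strongly connected directed graph having a vertex with at least two outgoing edges. The space of bi-infinite paths contains an infinite minimal $F$-subshift in which every edge occurs.
\end{lemma}

\begin{proof}
There is $d$ such that from any vertex to any vertex there are two paths of length at most $d$, neither of which is an initial segment of the other. Let $w_1$ be a path through all edges. Form $w_{j+1}$ by joining $F$-translates of $w_j$ by paths of length at most $d$. Use every translate, and let $w_j$ itself occur at least twice, followed by two joining paths as in the first sentence.

Let $X'$ consist of the bi-infinite paths each of whose finite subpaths occurs in some $w_j$. It is non-empty and $F$-invariant. For $i>j$, the path $w_i$ consists of translates of $w_{j+1}$ separated by at most $d$ edges, and each of these translates contains $w_j$. So $w_j$ occurs with bounded gaps in every point of $X'$, and $X'$ is minimal. It has arbitrarily long words with two different extensions to the right, so it is infinite.
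\end{proof}

\begin{proposition}\label{prop:newmodel}
Let $W\subseteq P$ be a finite set whose elements all move a point $u$ of the rigid defect $\Omega$. Then $P$ has a model over $F$ in which all elements of $W$ move a common point.
\end{proposition}

\begin{proof}
Let $F$ act on the alphabet of $X$ through $E$. Add new letters $F\times\{-2,\dots,2\}$, with $F$ acting by left translation. Define a sequence $\xi$ by $\xi_n=(1,n)$ for $|n|\le2$, and $\xi_n=x^\pm_n$ for $\pm n>2$. The map $(f,n)\mapsto fT^n\xi$ is injective, and we identify $\Omega$ with its image. Then $X_1=X\cup\Omega$ is a separated $F$-subshift without periodic points, in which the points of $\Omega$ are isolated. By the definition of a defect, the actions of $P$ on $X$ and on $\Omega$ together come from a continuous cocycle on $X_1$.

Let $w$ be a word of length $3$ in $X_1$, and let $\gamma=\gamma_{[w]}$, acting on $X_1$. We claim that some $k_w\in K$ acts on $X_1$ as $\gamma$. The restriction of $\gamma$ to $X$ lies in $Q(X)$, so it is induced by some $k\in K$. On $X_1$ we then have $k=\theta\gamma$, where $\theta$ is a finitary permutation of $\Omega$ preserving the rows. Since $\gamma^3=1$, we get $k^4=\theta'\gamma$, where $\theta'$ is a product of four conjugates of $\theta$ by powers of $\gamma$. Thus $\theta'$ is even on each row, and the claim follows from Lemma~\ref{lm:alt}.

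For large $D$, consider the graph whose vertices and edges are the words in $X_1$ of lengths $D-1$ and $D$, respectively. The words in $X$ form a strongly connected subgraph which is not a cycle, and each $f\xi$ traces a path that begins and ends in this subgraph. Lemma~\ref{lm:minimal} gives an infinite minimal $F$-subshift $X'$ with the same words of length $D$ as $X_1$. It is separated, and $F$ acts faithfully on it because the new letters occur.

Transfer the cocycle to $X'$ by Lemma~\ref{lm:transfer}, keeping the formulas for the elements of $W$, for the elements $k_w$, and for a finite generating set of $K$. By Theorem~\ref{thm:full}(ii), the image of $K$ in the topological full group of $X'$ contains $Q(X')$. The index of each generator of $K$ can be computed from any sufficiently long word. For large $D$ we may use a word of $X$, and on $X$ the index is zero because $|\Gamma:Q(X)|<\infty$. So the image of $K$ is a finitely generated subgroup of $[[T]]_0$. By Theorem~\ref{thm:full}(i), $Q(X')$ has finite index in it. Hence $X'$ is a model.

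Finally, take $y\in X'$ which agrees with $u$ on a central window of length $D$. For large $D$ and $g\in W$, the image of $g$ in $F$ and the integer $c(g,y)=c(g,u)$ are not both trivial. So $gy\ne y$, by freeness.
\end{proof}

\subsection{Construction of rigid defects}

Fix a model $X$ of $P$ over $E$, and a point $x\in X$. The orbits of $P$ on $X$ are those of $E\times\Z$. By compactness, $P$ has a finite symmetric generating set $S$ such that for all $y\in X$, $e\in E$ and $i\in\{0,1\}$, some $s\in S$ has $q(s)=e$ and $c(s,y)=i$. We regard $P$-sets as Schreier graphs with respect to $S$. For each interval $I\subseteq\Z$, the subgraph of the strip $(E,x)$ spanned by $E\times I$ is then connected.

\begin{lemma}\label{lm:connected}
Let $Y$ be a finite transitive $P$-set over $E$. For all sufficiently long intervals $I$, the set $Y\times I$ spans a connected subgraph of the strip $(Y,x)$.
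\end{lemma}

\begin{proof}
We may assume that $I$ is finite. Let $n$ be a midpoint of $I$. Lifting paths from $E\times I$, we can join each vertex to $Y\times\{n\}$ inside $Y\times I$. It remains to join $(y,n)$ to $(y',n)$ in the strip by a path whose length is bounded independently of $n$. First apply a fixed element of $P$ taking $y$ to $y'$. This changes $n$ by a bounded amount. Then restore $n$, one unit at a time, using fixed lifts of the elements $\gamma_{[b]}^{\pm1}$ that act trivially on $Y$.
\end{proof}

Let $\ell$ bound the lengths of a finite set of defining relators in $S$, including the words $ss^{-1}$. Put $\delta=\max\{|c(s,y)|:s\in S,\ y\in X\}$ and $R=(\ell+2)\delta$. The next lemma cuts two isomorphic pieces of a Schreier graph in the middle and reconnects them crosswise.

\begin{lemma}\label{lm:surgery}
Let $C$ be a subset of a $P$-set, let $\tau$ be an involution of $C$, and let $h\colon C\to\{-R,\dots,R\}$ satisfy $h\circ\tau=h$. Suppose that
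$$su\in C,\qquad |h(su)-h(u)|\le\delta,\qquad s\tau u=\tau su,$$
for all $s\in S$ and all $u\in C$ with $|h(u)|\le R-\delta$. Put $s*u=\tau su$ if $u\in C$, $|h(u)|\le\delta$ and exactly one of $h(u)$, $h(su)$ is positive. Put $s*u=su$ otherwise. Then $*$ defines an action of $P$.
\end{lemma}

\begin{proof}
We must show that each relator, read from any point $u$, gives a closed path for the new rule. This is clear if the old path uses no altered edge. Otherwise the old path passes through a point of $C$ with $|h|\le\delta$. It then lies in $C_0=\{v\in C:|h(v)|\le R-\delta\}$, and its image under $\tau$ is the old path from $\tau u$. Let $\tau^+$ be equal to $\tau$ where $h>0$, and to the identity elsewhere. On $C_0$ we have $s*v=\tau^+s\tau^+v$. So the new path from $u$ is the image under $\tau^+$ of the old path from $\tau^+u$, and it is closed.
\end{proof}

We also need finite approximations of strips. Take $d$ such that $c(s,y)$ depends only on $y_{-d},\dots,y_d$, for $s\in S$, and take $D\ge R+d$ as in Lemma~\ref{lm:transfer}, applied to $S$. Call $m>2D$ a \emph{return time} if $x_{i+m}=x_i$ for $|i|\le D$. By minimality there are arbitrarily large return times. The $m$-periodic sequence that agrees with $x$ on $[0,m)$ also agrees with $x$ on $[-D,m+D]$, so its words of length $D$ occur in $X$. Transfer the cocycle to its $E\times\Z$-orbit, and reduce the associated strips modulo $m$. For each finite $P$-set $Y$ over $E$ we obtain a finite $P$-set
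$$Y[m]=Y\times\Z/m\Z$$
over $E$, on which each $s\in S$ acts by the formula \eqref{eq:strip} for $-R\le n\le m$. The $P$-set $E[m]$ is transitive. If $g$ is non-trivial in $\Gamma$, then it moves $T^nx$ for arbitrarily large $n$. Hence it moves a point $(1,n)$ of $E[m]$, for all large return times $m$.

\begin{proposition}\label{prop:defects}
Let $W\subseteq P$ be a finite set of elements that are non-trivial in $\Gamma$.
\begin{enumerate}
\item There is a rigid defect over $E$ in which all elements of $W$ move a common point.
\item There is a rigid defect over a finite quotient $F$ in which all elements of $W$ are non-trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(i). Write $W=\{g_1,\dots,g_k\}$. Take a return time $m_0>|\Gamma:Q(X)|$. The transitive action on $Y_0=E[m_0]$ does not factor through $\Gamma$, so some $g_0\in\Ker(P\to\Gamma)$ moves the point $(1,0)$. Put $n_0=0$. For $j=1,\dots,k+1$, choose a return time $m_j$ so large that $Y_{j-1}\times[1,m_j]$ is connected, by Lemma~\ref{lm:connected}, and put $Y_j=Y_{j-1}[m_j]$. Then $Y_j$ is transitive. For $j\le k$, we also require that $g_j$ moves a point $(1,n_j)$ of $E[m_j]$.

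The set $Y=Y_{k+1}=E\times\prod_j\Z/m_j\Z$ maps equivariantly to each $E[m_j]$. Hence $g_0,\dots,g_k$ all move
$$u=(1,n_0,\dots,n_k,\lfloor m_{k+1}/2\rfloor).$$
Apply Lemma~\ref{lm:surgery} to the disjoint union of the strip $(E,x)$ and $Y$. Here $\tau$ interchanges $(e,i)$ and $(e,i,\dots,i)$, for $e\in E$ and $|i|\le R$, and $h=i$ at both points.

The subgraphs $E\times(-\infty,0]$ and $E\times[1,\infty)$ are unaltered, and so are the edges of $Y$ coming from $Y_k\times[1,m_{k+1}]$. These three graphs are connected, and altered edges join each of the first two to the third. The new action is therefore transitive. If $m_{k+1}$ is large enough, fixed words for $g_0,\dots,g_k$, read from $u$, meet no altered edge. So these elements still move $u$.

For each $e\in E$, insert the $M=\prod_jm_j$ points of $Y$ over $e$ between $(e,0)$ and $(e,1)$, and renumber. We obtain a defect over $E$, with $x^-=x$ and $x^+=T^{-M}x$. The element $g_0$ gives (R1), and (R2) is automatic when $F=E$.

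\medskip
(ii). Take a return time $m>|\Gamma:Q(X)|$ such that all elements of $W$ act non-trivially on $Z=E[m]$. Let $F$ be the image of $P$ in $\mathrm{Sym}(Z)$. Since $|F|\ge m$, the map $P\to F$ does not factor through $\Gamma$. So (R1) holds for every defect over $F$.

For each $z\in Z$, choose integers $n_z$ and $n'_z$ such that $T^{n_z}x$ and $T^{n'_z}x$ agree with $\bar zx$ on $[-D,D]$. We call these $2|Z|$ integers the \emph{cuts}. By minimality, we can arrange that the distance between any two cuts exceeds both $2R$ and the length required in Lemma~\ref{lm:connected} for $Y=F$. In the strip $(F,x)$, put
$$C_z=\big\{(f,n+i): n\in\{n_z,n'_z\},\ |i|\le R,\ fz\in E\times\{i\}\big\}.$$
Let $\tau$ interchange $(f,n_z+i)$ and $(f,n'_z+i)$, and let $h=i$ at both points. For such points, $fz=(\bar f\bar z,i)$. A generator $s$ adds the same integer $c(s,\bar f\bar zT^ix)$ to the second coordinates of $(f,n_z+i)$, of $(f,n'_z+i)$ and of $fz$. So Lemma~\ref{lm:surgery} applies to $C_z$. The sets $C_z$ are disjoint, and we apply the lemma to each of them in turn. Denote the resulting action by $*$.

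Let $a\in F$ satisfy $\bar a=1$. The map $r_a(f,n)=(fa,n)$ is an automorphism of the original strip. Call an edge of the strip \emph{safe} if neither it nor its image under $r_a$ has been altered. We claim that the safe edges connect $F\times\Z$. Divide $\Z$ into intervals by separating $n$ from $n+1$ at each cut $n$. For each of these intervals $I$, the graph $F\times I$ is connected and its edges are safe. Consider a cut $n\in\{n_z,n'_z\}$. The proportion of $f\in F$ with $fz\in E\times\{0\}$ is $1/m<1/2$. So there is $f$ such that neither $(f,n)$ nor $(fa,n)$ lies in $C_z$, and an edge from $(f,n)$ to $F\times\{n+1\}$ is then safe. This proves the claim. Taking $a=1$, we see that $*$ is transitive, so it is a defect.

Suppose that a $*$-equivariant map agrees with $r_a$ at one point. Following safe edges, we see that it equals $r_a$ everywhere. Given $z\in Z$, choose $f$ with $fz\in E\times\{0\}$, and $s\in S$ which takes $(f,n_z)$ into $F\times\{n_z+1\}$ in the original strip. Then $s*(f,n_z)$ lies in $F\times\{n'_z+1\}$, and hence so does $s*(fa,n_z)$. The latter edge has thus been altered, so $faz\in E\times\{0\}$. As $\bar a=1$, this gives $faz=fz$. Therefore $a$ fixes every $z\in Z$, so $a=1$. This proves (R2).
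\end{proof}

\subsection{The proof of Theorem~\ref{thm:groups}}\label{sec:proof}

Let $E_0=\Z/n\Z$ if $n<\infty$, and let $E_0$ be trivial if $n=\infty$. Lemma~\ref{lm:minimal}, applied to the graph with one vertex and edge set $E_0\times\{0,1\}$, gives an infinite minimal subshift $X_0$ with a faithful action of $E_0$. Let $P_0$ be a finitely presented group mapping onto $\Gamma_0=Q(X_0)\rtimes E_0$. The kernel of $P_0\to E_0$ is finitely generated and maps onto the perfect group $Q(X_0)$. After adding finitely many relations, we may assume that this kernel is perfect. Fix a finite generating set of $P_0$.

We construct surjections $P_0\to P_1\to\cdots$ of finitely presented groups, models $X_j$ of $P_j$ over $E_j$ with images $\Gamma_j$, and finite subsets $\emptyset=W_0\subseteq W_1\subseteq\cdots$ of $P_0$, such that the elements of $W_j$ are non-trivial in $\Gamma_j$.

Given stage $j$, apply Proposition~\ref{prop:defects} to $W_j$, using (i) if $n<\infty$ and (ii) if $n=\infty$. Proposition~\ref{prop:newmodel} then gives a model $X_{j+1}$ of $P_j$ over a group $E_{j+1}$, with image $\Gamma_{j+1}$, and a non-empty clopen set $V\subseteq X_{j+1}$ such that $gV\cap V=\emptyset$ for all $g\in W_j$. The even permutations of five disjoint shifts of a small clopen set, all contained in $V$, form a subgroup $L\cong A_5$ of $Q(X_{j+1})$. For $g\in W_j$, the groups $L$ and $g^{-1}Lg$ have disjoint supports. So they commute, and $[g,t]$ is a non-trivial element of $Q(X_{j+1})$ for $1\ne t\in L$. The normal closure of $g$ in $\Gamma_{j+1}$ therefore contains $Q(X_{j+1})$.

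Obtain $P_{j+1}$ from $P_j$ by imposing finitely many relations that hold in $\Gamma_{j+1}$, chosen so that the following hold in $P_{j+1}$:
\begin{itemize}
\item[(1)] each element of $P_0$ of length at most $j$ which is trivial in $\Gamma_{j+1}$ is trivial;
\item[(2)] $L$ lifts to a subgroup $L_j\cong A_5$ which commutes with $g^{-1}L_jg$ for all $g\in W_j$;
\item[(3)] the normal closure of each $g\in W_j$ contains the preimage of $Q(X_{j+1})$;
\item[(4)] some finitely supported probability measure $\nu$ satisfies $\|s\nu-\nu\|_1<1/(j+1)$ for all the fixed generators $s$.
\end{itemize}
Finitely many relations suffice for (3), since the preimage of $Q(X_{j+1})$ in $P_j$ has finite index and so is finitely generated. For (4) we use amenability of $\Gamma_{j+1}$. The model $X_{j+1}$ descends to $P_{j+1}$. Let $W_{j+1}$ consist of $W_j$, of the elements of length at most $j$ that are non-trivial in $\Gamma_{j+1}$, and of a preimage of a non-trivial element of $L_j$.

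Let $G$ be the direct limit of the groups $P_j$. It is finitely generated, and it is amenable because (4) passes to quotients. An element of $W_j$ is non-trivial in $P_i$ for all $i\ge j$, and hence in $G$. In particular, each $L_j$ embeds in $G$. By (1), every non-trivial element of $G$ is represented in some $W_j$. So (2) shows that Proposition~\ref{prop:criterion} applies, and (3) shows that $G$ is just-infinite. If $J$ is a non-zero ideal of $\C[G]$, or a non-zero closed ideal of $C^*(G)$, then
$$G_J=\{g\in G:1-g\in J\}$$
is a non-trivial normal subgroup, and the codimension of $J$ is at most $|G:G_J|<\infty$. Both algebras are thus just-infinite.

Suppose that $n<\infty$, so that $E_j=E_0$ for all $j$. The kernel of $P_j\to E_0$ is perfect, so it acts on $X_j$ by elements of $Q(X_j)$. By (3), every non-trivial normal subgroup of $G$ contains the kernel of $G\to E_0$. Hence every non-zero closed ideal contains the kernel of $C^*(G)\to C^*(E_0)\cong\C^n$. This gives $\Prim(C^*(G))\cong Y_n$, as well as (i).

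Suppose that $n=\infty$. The maps $P_i\to E_j$, $i\ge j$, are compatible, so each $E_j$ is a quotient of $G$. The elements of $W_j$ are non-trivial in $E_{j+1}$, so $G$ is residually finite. It thus has infinitely many inequivalent finite dimensional irreducible representations, and $\Prim(C^*(G))\cong Y_\infty$ by Theorem~\ref{thm:class}.

Finally, let $H$ be a normal subgroup of finite index in $G$, and let $M\ne1$ be normal in $H$, with $G$-conjugates $M_1,\dots,M_k$. Their product is normal in $G$, so they are infinite. For $0\ne b\in\C[G]$, only finitely many $g\in G$ satisfy $bg=b$. We can therefore choose $g_i\in M_i$ with $(1-g_1)\cdots(1-g_k)\ne0$. This element acts as zero on $\ell^2(G/M)$, because each $H$-orbit in $G/M$ is fixed pointwise by some $M_i$; cf.\ the proof of \cite[Theorem 7.10]{GMR}. Since $\C[G]$ is just-infinite, $G/M$ is finite. This proves (ii). \qed

\medskip
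The construction imposes new relations at each stage, and we leave the following open.

\begin{question}
Is there a finitely presented group $G$ such that $C^*(G)$ is just-infinite?
\end{question}

\section{Algebras associated with weakly branch groups}\label{sec:koopman}

In this section, $G$ is a countable group acting faithfully and level transitively on a spherically homogeneous rooted tree $\cT$, with levels $V_n$. We denote by $\pi$ its Koopman representation for the uniform measure on $\partial\cT$. The rigid stabilizer $\rist_G(v)$ consists of the elements acting trivially outside the subtree $\cT_v$ below $v$, and $\rist_G(n)=\prod_{v\in V_n}\rist_G(v)$. The group is \emph{weakly branch} if all the normal subgroups $\rist_G(n)$ are non-trivial, and \emph{branch} if they all have finite index.

A point $x\in\partial\cT$ is \emph{regular} if each element of its stabilizer $G_x$ fixes a neighborhood of $x$ pointwise. Regular points exist by Baire's theorem, and they form an invariant set. Fix such a point $x$, with vertices $x_n\in V_n$, and let $\rho$ be the permutation representation on $\ell^2(Gx)$. For $U\subseteq\partial\cT$, let $p_U$ be the projection onto $\ell^2(U\cap Gx)$, and write $p_v=p_{\partial\cT_v}$.

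\begin{theorem}\label{thm:koopman}
Let $G$ be weakly branch. Then $C^*_\pi(G)$ is just-infinite if and only if the following two conditions hold:
\begin{itemize}
\item[\rm(a)] $\rho$ has almost invariant unit vectors;
\item[\rm(b)] each $\rist_G(n)$ has finitely many orbits on $Gx$.
\end{itemize}
Condition {\rm(b)} alone implies that $C^*_\rho(G)$ is just-infinite. In particular, $C^*_\rho(G)$ is just-infinite for every branch group, and $C^*_\pi(G)$ is RFD and just-infinite for every amenable branch group.
\end{theorem}

\noindent The group $G$ itself need not be just-infinite here. The proof uses two lemmas. The first goes back to Bartholdi and Grigorchuk, \cite{BG}, see also \cite{DG}; we include the short argument.

\begin{lemma}\label{lm:weak}
The representation $\rho$ is weakly contained in $\pi$, and the two are weakly equivalent if and only if {\rm(a)} holds.
\end{lemma}

\begin{proof}
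The indicator functions $1_{G_{x_n}}$ are vector states of $\pi$, and they converge pointwise to $1_{G_x}$. This gives the first claim. As $\pi$ contains the trivial representation, weak equivalence implies (a). Conversely, let $\{\eta_i\}$ be almost invariant unit vectors, and let $v\in V_n$. Since $\rho(g)p_v=p_{gv}\rho(g)$, we have
$$|V_n|\,\langle\rho(g)p_v\eta_i,p_v\eta_i\rangle\to1_{G_v}(g).$$
So $\rho$ weakly contains each $\ell^2(V_n)$, and hence $\pi$.
\end{proof}

\begin{lemma}\label{lm:rist}
Let $J$ be a non-zero closed ideal of $C^*_\rho(G)$. There is $n$ such that, with $N=\rist_G(n)$:
\begin{enumerate}
\item $1-\rho(h)\in J$ for all $h\in N$;
\item if $N\backslash Gx$ is finite, then $\rho(b)\in J$ for each $b\in\C[G]$ which acts as zero on $\ell^2(N\backslash Gx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). A non-zero positive element of $J$ has a non-zero diagonal entry. Conjugating and scaling, we find $a\in J$ with $\langle a\delta_x,\delta_x\rangle=1$. Choose $b=\sum b_gg\in\C[G]$ with $\|a-\rho(b)\|<1$ and $\sum_{g\in G_x}b_g=1$. By regularity, there is $v=x_n$ such that each $g$ in the support of $b$ either moves $v$ or fixes $\partial\cT_v$ pointwise. Thus $p_v\rho(b)p_v=p_v$. For $h\in\rist_G(v)$, the element $z=1-\rho(h)$ satisfies $z=p_vz$, so $z^*\rho(b)z=z^*z$. By Lemma~\ref{lm:excise}, $z\in J$. The conjugates of $\rist_G(v)$ generate $N$, and (i) follows.

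(ii). Let $b=\sum b_gg$ be as in (ii). Take a state on $C^*_\rho(G)$ that vanishes on $J$, extend it to $B(\ell^2(Gx))$, and let $\xi$ be the cyclic vector in the GNS representation of the extension. It suffices to show that $\eta=\rho(b)\xi$ is zero. By (i), both $\xi$ and $\eta$ are $N$-invariant.

Fix $y\in Gx$. If $g_1^{-1}y$ and $g_2^{-1}y$ lie in the same $N$-orbit, then $g_2^{-1}$ agrees with $(g_1h)^{-1}$ at $y$ for some $h\in N$. By regularity they agree near $y$. So $p_U\rho(g_2)\xi=p_U\rho(g_1)\xi$ for all small clopen neighborhoods $U$ of $y$. For each $N$-orbit $O$, the sum of the $b_g$ with $g^{-1}y\in O$ is a matrix entry of $b$ on $\ell^2(N\backslash Gx)$, so it is zero. Hence $p_U\eta=0$ for some such $U$.

The union $V$ of all clopen sets $U$ with $p_U\eta=0$ is therefore an open $N$-invariant set containing $Gx$. Each $y'\in\partial\cT$ lies in the closure of one of the finitely many orbits $Ny\subseteq Gx$. As $N$ acts by isometries, $y$ then lies in the closure of $Ny'$, so $y'\in V$. Thus $V=\partial\cT$, and $\eta=0$ by compactness.
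\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:koopman}]
The algebra $C^*_\rho(G)$ is infinite dimensional, since $\rho$ is cyclic and $Gx$ is infinite. Under (b) it is just-infinite, by Lemma~\ref{lm:rist}. If (a) also holds, it is isomorphic to $C^*_\pi(G)$, by Lemma~\ref{lm:weak}. The latter is RFD, as the representations $\ell^2(V_n)$ separate its points.

Conversely, suppose that $C^*_\pi(G)$ is just-infinite. The surjection onto $C^*_\rho(G)$ is then injective, so (a) holds. Let $N=\rist_G(n)\ne1$. Observe that a subgroup $H\supseteq N$ has finite index whenever $1_H$ defines a state on $C^*_\pi(G)$. Indeed, the associated cyclic representation on $\ell^2(G/H)$ is trivial on $N$, so it is not faithful.

The functions $1_{NG_{x_k}}$ are vector states of $\pi$, given by the normalized indicator functions of the sets $N\partial\cT_{x_k}$. They converge to the indicator function of the stabilizer of $Y=\overline{Nx}$. So $Y$ has finitely many translates, say $m$. These partition $\partial\cT$.

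Put $H=NG_x$. For $y\in Y\cap Gx$, both $Nx$ and $Ny$ are dense in $Y$, and regularity gives $NG_y=H$. So every $N$-orbit $O\subseteq Y\cap Gx$ has stabilizer $H$. For almost invariant unit vectors $\eta_i$, summing over these orbits gives
$$m\sum_O\langle\rho(g)p_O\eta_i,p_O\eta_i\rangle
=m\,1_H(g)\,\langle\rho(g)p_Y\eta_i,p_Y\eta_i\rangle\to1_H(g).$$
Hence $|N\backslash Gx|=|G:H|$ is finite, which is (b).
\end{proof}

For the Grigorchuk group $\cG$, the representation on $\ell^2(V_k)$ is the sum of the trivial representation and of inequivalent non-trivial irreducible representations $\pi_n^\perp$ of dimension $2^n$, $0\le n<k$; see \cite[Section 7]{GMR}.

\begin{corollary}
The \Cs{} $C^*_\pi(\cG)$ is just-infinite. Its non-zero primitive ideals are the kernels of the trivial representation and of the $\pi_n^\perp$, $n\ge0$. Its characteristic sequence is thus $1,1,2,4,8,\dots$.
\end{corollary}

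\begin{proof}
The first claim holds because $\cG$ is an amenable branch group. We use two further known facts. Each finite index subgroup of $\cG$ contains a level stabilizer $\mathrm{St}_\cG(k)$, \cite{Gr}; and the sections of $\mathrm{St}_\cG(k)$ at any $v\in V_k$ make up all of $\cG$, \cite{UA}. By the second fact and self-similarity, $\mathrm{St}_\cG(k)$ is transitive on $\cG x\cap\partial\cT_v$. So each $\cG$-set $\rist_\cG(n)\backslash\cG x$ is a quotient of some $V_k$. By Lemma~\ref{lm:rist}(ii), every proper quotient of $C^*_\pi(\cG)$ factors through its representation on some $\ell^2(V_k)$.
\end{proof}

\begin{example}[The Basilica group]
Let $G$ be generated by $a=(1,b)$ and $b=(1,a)\varepsilon$, where $\varepsilon$ interchanges the two halves of the binary tree. This group is amenable, \cite{BV}, and $\rist_G(n)$ contains a copy of $[G,G]$ below each vertex of level $n$, \cite{GZ}. Both $a$ and $b^2=(a,a)$ fix non-empty open sets pointwise, so they have conjugates in every stabilizer $G_y$. Hence $[G,G]$ has at most two orbits on each $G$-orbit, and $\rist_G(n)$ has at most $2^{n+1}$. So $C^*_\pi(G)$ is just-infinite, although $G$ maps onto $\Z^2$.
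\end{example}

\begin{example}[Neither condition can be omitted]
Let $G$ consist of the automorphisms of the coset tree of $\Z_2^2$ (where $\Z_2$ denotes the $2$-adic integers) which locally agree with elements of $\Z^2\rtimes\mathrm{SL}_2(\Z)$. Then $\rist_G(n)$ is the whole level stabilizer, so $G$ is branch and (b) holds. However, the non-amenable group $\mathrm{SL}_2(\Z)$ acts freely on each regular orbit, so (a) fails.

Next, consider the tree with boundary $\prod_{k\ge2}\Z/k\Z$. Let $\Phi$ be its locally finite group of finitary automorphisms, and let $t$ add $1$ in every coordinate. Then $G=\Phi\rtimes\langle t\rangle$ is amenable and weakly branch. For $n\ge1$, $\rist_G(n)$ lies in $\Phi$, which has infinitely many orbits on each $G$-orbit. So (a) holds and (b) fails.
\end{example}

{\small
\begin{thebibliography}{99}

\bibitem{AS} R.~J. Archbold and J.~S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994).

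\bibitem{Ba} L.~Bartholdi, \emph{Branch rings, thinned rings, tree enveloping rings}, Israel J. Math. \textbf{154} (2006).

\bibitem{BG} L.~Bartholdi and R.~Grigorchuk, \emph{On the spectrum of Hecke type operators related to some fractal groups}, Proc. Steklov Inst. Math. \textbf{231} (2000).

\bibitem{BV} L.~Bartholdi and B.~Vir\'ag, \emph{Amenability via random walks}, Duke Math. J. \textbf{130} (2005).

\bibitem{BGS} V.~Belyaev, R.~Grigorchuk and P.~Shumyatsky, \emph{On just-infiniteness of locally finite groups and their $C^*$-algebras}, arXiv:1606.07648.

\bibitem{BO} M.~G. Benli and A.~\"Ozdemir, \emph{Finitely presented covers of topological full groups}, arXiv:2611.09862.

\bibitem{BHPS} K.~Bonvallet, B.~Hartley, D.~S. Passman and M.~K. Smith, \emph{Group rings with simple augmentation ideals}, Proc. Amer. Math. Soc. \textbf{56} (1976).

\bibitem{DM} J.~D. Dixon and B.~Mortimer, \emph{Permutation groups}, Springer, 1996.

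\bibitem{DG} A.~Dudko and R.~Grigorchuk, \emph{On spectra of Koopman, groupoid and quasi-regular representations}, arXiv:1510.00897.

\bibitem{GPS} T.~Giordano, I.~F. Putnam and C.~F. Skau, \emph{Full groups of Cantor minimal systems}, Israel J. Math. \textbf{111} (1999).

\bibitem{Gr} R.~Grigorchuk, \emph{Just infinite branch groups}, New horizons in pro-$p$ groups, Progr. Math. \textbf{184}, Birkh\"auser, 2000, 121--179.

\bibitem{GM} R.~Grigorchuk and K.~Medynets, \emph{On algebraic properties of topological full groups}, arXiv:1105.0719.

\bibitem{GMR} R.~Grigorchuk, M.~Musat and M.~R\o rdam, \emph{Just-infinite $C^*$-algebras}, Comment. Math. Helv. \textbf{93} (2018), 157--201; arXiv:1604.08774.

\bibitem{GS} R.~Grigorchuk and P.~Shumyatsky, \emph{On just-infinite periodic locally soluble groups}, arXiv:1611.08739.

\bibitem{GZ} R.~Grigorchuk and A.~\.Zuk, \emph{On a torsion-free weakly branch group defined by a three state automaton}, Internat. J. Algebra Comput. \textbf{12} (2002).

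\bibitem{JM} K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise translations and simple amenable groups}, Ann. of Math. \textbf{178} (2013).

\bibitem{Ma} H.~Matui, \emph{Some remarks on topological full groups of Cantor minimal systems}, Internat. J. Math. \textbf{17} (2006); arXiv:math/0404117.

\bibitem{OOS} A.~Yu. Olshanskii, D.~V. Osin and M.~V. Sapir, \emph{Lacunary hyperbolic groups}, Geom. Topol. \textbf{13} (2009).

\bibitem{Pe} G.~K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{Ro} M.~R\o rdam, \emph{Just-infinite $C^*$-algebras and their invariants}, arXiv:1705.02818.

\bibitem{Sc} E.~Scarparo, \emph{On the $C^*$-algebra generated by the Koopman representation of a topological full group}, arXiv:1705.07665.

\bibitem{UA} J.~Uria-Albizuri, \emph{On the concept of fractality for groups of automorphisms of a regular rooted tree}, Reports@SCM \textbf{2} (2016).

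\end{thebibliography}}

\end{document}
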